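# Almost bipartite graphs of uncountable chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two problems arising from the 1982 paper of Erdős, Hajnal and Szemerédi on almost bipartite graphs. First, every uncountably chromatic graph has $n$-vertex subgraphs that need a superlinear number of edge deletions to become bipartite. This is a theorem of ZFC, and it is sharp. Second, it is independent of ZFC whether some graph of size and chromatic number $\aleph_1$ has independent sets of linear size in all its finite subgraphs. Both solutions use random generic structures on uncountable sets.

## 1. Introduction

For an infinite graph $G$, define:

- $h_G(n)$, the least number such that every $n$-vertex subgraph can be made bipartite by deleting at most that many edges;
- $\alpha_G(n)$, the largest number such that every set of $n$ vertices contains an independent set of that size.

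The following questions go back to Erdős, Hajnal and Szemerédi [EHS]; see also [E]. They appear in Problems 111 and 75 of Bloom's list of Erdős problems.

**Problem 1.** Does $h_G(n)/n\to\infty$ whenever $\chi(G)\ge\aleph_1$?

**Problem 2.** Is there a graph with $|G|=\chi(G)=\aleph_1$ and $\alpha_G(n)\ge cn$ for some $c>0$?

### Previous results

An uncountably chromatic graph contains infinitely many disjoint odd cycles of one length, so $h_G(n)=\Omega(n)$. To my knowledge, this was the best general lower bound. In [EHS] there are graphs of arbitrarily large chromatic number with $h_G(n)=O(n^{3/2})$. Lambie-Hanson's construction [L] gives, for any $\rho(n)\to\infty$, an $\aleph_1$-chromatic graph of size $2^{\aleph_1}$ with $h_G(n)\le n\rho(n)$. This bound is not stated in [L], but it is immediate from the proof there. A companion problem was solved in 2026: if $h_G$ diverges slowly enough, then $\chi(G)\le3$ (see [AB]). That result concerns growth far below linear.

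For Problem 2, [EHS] gives uncountably chromatic graphs with $\alpha_G(n)\ge(\frac12-\varepsilon)n$, but they have more than $2^{\aleph_0}$ vertices. At size $\aleph_1$, Komjáth and Shelah [KS] (by forcing) and Lambie-Hanson [L] (from $\diamondsuit$) made the chromatic numbers of finite subgraphs grow arbitrarily slowly. This makes $n/\alpha_G(n)$ grow arbitrarily slowly, but does not bound it.

### New results

**Theorem A.** If $\chi(G)>\aleph_0$, then $h_G(n)/n\to\infty$.

**Theorem B.** For every $\rho:\mathbb N\to\mathbb N$ tending to infinity, there is a graph with $|G|=2^{\aleph_0}$ and $\chi(G)=\aleph_1$ such that, for all $n$,
$$\alpha_G(n)\ge n/5\qquad\text{and}\qquad h_G(n)\le n\rho(n).$$

The *blow-up* $H[t]$ of a finite graph $H$ replaces each vertex by $t$ vertices and each edge by a complete bipartite graph. Write $\alpha(H)$ for the independence number. Consider the following statement.

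> $(*)$ If $|G|=\chi(G)=\aleph_1$ and $\varepsilon>0$, then there is a finite graph $H$ with $\alpha(H)<\varepsilon|H|$ such that $G$ contains every $H[t]$ as a subgraph.

**Theorem C.** The Proper Forcing Axiom implies $(*)$. Moreover, if ZFC is consistent, then so is ZFC $+\,(*)$.

Since $\alpha(H[t])=t\alpha(H)$, statement $(*)$ gives $\alpha_G(n)\le\varepsilon n+|H|$, and hence $\alpha_G(n)=o(n)$. Under CH, the graph of Theorem B has size $\aleph_1$. We obtain:

**Corollary.** Problem 1 has a positive answer. Problem 2 is independent of ZFC.

### Method

Ackerman, Freer, Golshani, Mirabi and Patel [AFGMP] lift finite-dimensional distributions to a measure on structures with an uncountable underlying set. They then study the random generic structure through the algebra of events of that measure.

We apply this idea to a random generic cut in Theorem A, and to a random generic independent set in Theorem C. Their finite-dimensional distributions come from permutation invariance. Ours must respect a given graph, so we obtain them from interchangeable copies of finite configurations. A Hilbert space lemma then turns the measure into a countable colouring in the ground model.

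We write $x\sim y$ for adjacency.

## 2. From finite data to measures, and from measures to colourings

**Lemma 1.** Let $K\subseteq 2^V$ be nonempty and closed, and let $C\in\mathbb R$. Let $\psi_i:K\to\mathbb R$, for $i\in I$, be functions that each depend on finitely many coordinates. Suppose that for every list $i_1,\dots,i_L$, with repetitions allowed, some $\tau\in K$ satisfies $\sum_l\psi_{i_l}(\tau)\le CL$. Then there is a Radon probability measure $\mu$ on $K$ with $\int\psi_i\,d\mu\le C$ for all $i$.

*Proof.* Fix a finite $J\subseteq I$. There are finitely many vectors $(\psi_i(\tau))_{i\in J}$. By hypothesis, $\min_\tau\sum_{i\in J}w_i\psi_i(\tau)\le C$ for every rational probability vector $w$, and by continuity for every probability vector. The minimax theorem gives a finitely supported probability measure $\mu_J$ with $\int\psi_i\,d\mu_J\le C$ for all $i\in J$. Take a weak\* cluster point of the net $(\mu_J)$. ∎

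**Lemma 2.** In a real Hilbert space of any dimension, the following hold.

(a) The unit sphere is a countable union of sets $S$ with $\inf\{\|\xi+\eta\|:\xi,\eta\in S\}>0$.

(b) Let $\varepsilon>0$. Every subset of the unit ball of size at most $2^{\aleph_0}$ is a countable union of sets $S$ with $\langle\xi,\eta\rangle>-\varepsilon$ for all $\xi,\eta\in S$.

*Proof.* (a) Well-order an orthonormal basis. For a unit vector $\xi$, choose rationals $0<p<q$ such that no coordinate has absolute value in $(p,q)$ and some coordinate has absolute value at least $q$. Call the latter coordinates *large*. Colour $\xi$ by $p$, $q$ and the sign of its first large coordinate.

Let $\xi,\eta$ have the same colour, and consider the first coordinate at which either is large. There the other has the same sign or has absolute value at most $p$. Thus $\|\xi+\eta\|\ge q-p$.

(b) The closed span of the set has an orthonormal basis $(e_r)$ indexed by a subset of $2^\omega$. For each $\xi$, choose a finite rational combination $\xi'=\sum q_ie_{r_i}$ with $\|\xi'\|\le1$ and $\|\xi-\xi'\|<\varepsilon/2$. Choose $m$ such that the strings $r_i{\restriction}m$ are distinct. Colour $\xi$ by $m$ and the set of pairs $(r_i{\restriction}m,q_i)$.

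If $\xi,\eta$ have the same colour, any basis vector occurring in both $\xi'$ and $\eta'$ has the same coefficient in each. Hence $\langle\xi',\eta'\rangle\ge0$, and so $\langle\xi,\eta\rangle>-\varepsilon$. ∎

Part (b) is a form of the known fact that measure algebras of size continuum are $\sigma$-linked; see [DS].

## 3. Proof of Theorem A

**Proposition 3.** Let $G=(V,E)$ and $C\ge1$. Suppose every finite $W\subseteq V$ has a $2$-colouring with at most $C|W|$ monochromatic edges. Then $\chi(G)\le\aleph_0$.

This implies Theorem A. Indeed, let $\chi(G)>\aleph_0$ and fix $C$. Deleting countably many vertices leaves $G$ uncountably chromatic. So the proposition gives $\aleph_1$ disjoint finite sets $W$, each needing more than $C|W|$ deletions. Infinitely many have the same size $m$. Hence $h_G(n)\ge Cm\lfloor n/m\rfloor$, and $\liminf h_G(n)/n\ge C$.

We prove the proposition by induction on $\kappa=|V|$. We may assume that $V=\kappa$ is uncountable.

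For a large regular $\lambda$, take a continuous increasing chain $(M_\beta)_{\beta<\kappa}$ of elementary submodels of $H(\lambda)$ with
$$G\in M_0,\qquad \beta\subseteq M_\beta,\qquad |M_\beta|=|\beta|+\aleph_0.$$
A vertex has *level* $\beta$ if it lies in $M_{\beta+1}\setminus M_\beta$, and level $-1$ if it lies in $M_0$. Each level has size less than $\kappa$, so it is countably chromatic by induction. Let $D(y)$ be the set of neighbours of $y$ of strictly lower level.

### Step 1. Copying finite configurations

Call a finite set *rich* if it has infinitely many common neighbours. If $y$ has level $\beta\ge0$, then every finite $F\subseteq D(y)$ is rich. This is because its set of common neighbours belongs to $M_\beta$ and contains $y\notin M_\beta$.

An *embedding* of a finite $Z\subseteq V$ is an injection $Z\to V$ that maps edges to edges and rich sets to rich sets.

**Claim 1.** For finite $Z\subseteq V$, $\beta<\kappa$ and $m<\omega$, there are $m$ embeddings of $Z$ that fix $Z\cap M_\beta$ pointwise and map $Z\setminus M_\beta$ to pairwise disjoint subsets of $V\setminus M_\beta$.

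*Proof.* Put $M=M_\beta$ and $B=Z\setminus M$. We may assume $B\ne\emptyset$. Consider the family of all sets $e[B]$, where $e$ is an embedding fixing $Z\cap M$ pointwise. It is definable from $G$, $Z\cap M$ and a finite pattern, so it belongs to $M$. Let $\mathcal D\in M$ be a maximal pairwise disjoint subfamily.

If $|\mathcal D|\le|M|$, then $\mathcal D\subseteq M$, because $|M|\subseteq M$. Every member of $\mathcal D$ is then a subset of $M$ and so is disjoint from $B$, contradicting maximality. Hence $|\mathcal D|>|M|$. At most $|M|$ of its members meet $M$. ∎

### Step 2. A finite inequality

For $\tau\in2^V$, let $a_\tau(y,F)=|\{x\in F:\tau(x)=\tau(y)\}|$.

**Claim 2.** Let $Y$ be a nonempty finite set of vertices $y$ with $D(y)$ infinite. For $y\in Y$, let $F_y\subseteq D(y)$ be finite and let $w_y$ be a positive integer. Put $L=\sum w_y$. Then some $\tau$ satisfies
$$\sum_{y\in Y}w_y\,a_\tau(y,F_y)\le3CL.$$

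*Proof.* Enlarging the sets $F_y$ only strengthens the claim. Let $\beta_1>\dots>\beta_k$ be the levels that occur in $Y$, and let $Y_i$ be the part of $Y$ of level $\beta_i$.

*Choice of parameters.* Set $P_1=1$. For $i=1,\dots,k$ in turn, enlarge $F_y$ inside $D(y)$ so that
$$|F_y|>6CLP_i\qquad(y\in Y_i).\tag{1}$$
Then choose an integer
$$m_i\ge k\,\Big|Y\cup\bigcup\{F_y:y\in Y_1\cup\dots\cup Y_i\}\Big|,$$
and put $P_{i+1}=P_im_i$.

Let $N=P_{k+1}$ and $W=Y\cup\bigcup_yF_y$. Partition $W$ into
$$W_1=W\setminus M_{\beta_1},\qquad W_i=W\cap(M_{\beta_{i-1}}\setminus M_{\beta_i})\quad(2\le i\le k),\qquad W_{k+1}=W\cap M_{\beta_k}.$$
We have $Y_i\subseteq W_i$, and $F_y\subseteq W_{i+1}\cup\dots\cup W_{k+1}$ for $y\in Y_i$. It follows that $|W_1|\le L$ and $|W_{i+1}|\le m_i/k$.

*A tree of copies of $W$.* Put $Z_0=W$. Given $Z_{i-1}$, apply Claim 1 at $\beta_i$ to get embeddings $e^i_1,\dots,e^i_{m_i}$, and let $Z_i$ be the union of their images. For each of the $N$ sequences $j=(j_1,\dots,j_k)$ with $1\le j_i\le m_i$, define an embedding of $W$ by
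$$f_j=e^k_{j_k}\circ\dots\circ e^1_{j_1}.$$
A vertex $x\in W_i$ is fixed before step $i$, and its images are copied disjointly at each step from $i$ on. So, for $x\in W_i$ and $x'\in W$,
$$f_j(x)=f_{j'}(x')\iff x=x'\text{ and }j_l=j'_l\text{ for all }l\ge i.\tag{2}$$
Therefore $|Z_k|=\sum_i|W_i|N/P_i\le N(L+1)$.

Each set $f_j[F_y]$ is rich. For every pair $(j,y)$, choose $w_y$ common neighbours of this set, and call them the *test vertices* of $(j,y)$. Take all test vertices distinct and outside $Z_k$.

Together with $Z_k$, this gives at most $N(L+1)+NL\le3NL$ vertices. Take a $2$-colouring $\sigma$ of them with at most $3CNL$ monochromatic edges.

*Counting.* Put
$$a_j(y)=a_{\sigma\circ f_j}(y,F_y),\qquad b_j(y)=\min\{a_j(y),\,|F_y|-a_j(y)\}.$$
Whatever its colour, each test vertex of $(j,y)$ sends at least $b_j(y)$ monochromatic edges into $Z_k$. For $y\in Y_i$ and $x\in F_y$, (2) shows that the edge $f_j(x)f_j(y)$ determines $(x,y)$ and arises from exactly $P_i$ sequences $j$. Hence
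$$\sum_j\ \sum_{i=1}^k\sum_{y\in Y_i}\Big(w_yb_j(y)+\frac{a_j(y)}{P_i}\Big)\le3CNL.$$

Fix a $j$ whose contribution is at most $3CL$. For $y\in Y_i$, (1) gives
$$a_j(y)\le3CLP_i<|F_y|/2.$$
So $a_j(y)=b_j(y)$ for every $y$, and $\sum_yw_ya_j(y)\le3CL$. Any $\tau$ extending $\sigma\circ f_j$ works. ∎

### Step 3. The random generic cut

Apply Lemma 1 to the functions $\tau\mapsto a_\tau(y,F)$, where $D(y)$ is infinite and $F\subseteq D(y)$ is finite. Claim 2 verifies the hypothesis: given a list of pairs $(y,F)$, let $w_y$ count the occurrences of $y$, and let $F_y$ be the union of the corresponding sets. We obtain one measure $\mu$ on $2^V$ such that
$$\sum_{x\in D(y)}\mu\{\tau:\tau(x)=\tau(y)\}\le3C$$
whenever $D(y)$ is infinite.

Define unit vectors $\xi_v\in L^2(\mu)$ by $\xi_v(\tau)=(-1)^{\tau(v)}$. Since $\|\xi_x+\xi_y\|^2=4\mu\{\tau(x)=\tau(y)\}$, every vertex $y$ satisfies
$$\sum_{x\in D(y)}\|\xi_x+\xi_y\|^2<\infty.$$
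By Lemma 2(a), $V$ splits into countably many pieces such that each $y$ has only finitely many members of $D(y)$ in its own piece.

Refine this partition using proper $\omega$-colourings of the levels, so that no piece contains an edge within a level. Well-order each piece compatibly with the levels. Every vertex then has finitely many earlier neighbours in its piece, so the greedy algorithm colours the piece with $\omega$ colours. This proves Proposition 3 and Theorem A. ∎

## 4. Proof of Theorem B

We build a graph on a tree of countable structures, in the tradition of Hajnal and Komjáth (see [LU]). Labels control the odd cycles. They use the Specker patterns of Erdős and Hajnal, in the manner of [L]. A non-crossing condition gives the large independent sets. It was suggested by the on-line colouring of forests and by the twincut graphs of [B+].

### 4.1. Labels

Choose integers $1\le s_0\le s_1\le\cdots$ such that $\rho(n)\le k$ implies $n\le2s_k+1$. Split $\omega$ into consecutive intervals $I_k$ with $|I_k|=2(2s_k+1)(s_k+1)+1$. Put $s(i)=s_k$ for $i\in I_k$.

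Let $A$ be the set of strictly increasing functions $\omega\to\omega_1$. For $a,b\in A$, write $a\lhd_kb$ if
$$a(i+s(i))<b(i)<a(i+s(i)+1)\qquad\text{for all }i\in I_0\cup\dots\cup I_k.$$
Note that $a\lhd_lb$ implies $a\lhd_kb$ for $k\le l$.

**Lemma 4.**

(a) The symmetrisation of $\lhd_k$ has no closed walk of odd length at most $2s_k+1$.

(b) For every $c:A\to\omega$ there is $a\in A$ such that, for every $k$, some $b$ satisfies $a\lhd_kb$ and $c(b)=c(a)$.

*Proof.* (a) Put $s=s_k$, and let $a_0,\dots,a_l=a_0$ be such a walk. Say it has $p$ forward steps, where $a_t\lhd_ka_{t+1}$, and $q$ backward steps. Reversing the walk if necessary, assume $q>p$. Then $p\le s$.

Let $j_0$ be the midpoint of $I_k$. Put $j_{t+1}=j_t-s-1$ at a forward step and $j_{t+1}=j_t+s$ at a backward step. All $j_t$ lie in $I_k$, and in both cases $a_{t+1}(j_{t+1})<a_t(j_t)$. Thus $a_0(j_l)<a_0(j_0)$. But $j_l-j_0=qs-p(s+1)\ge s-p\ge0$, a contradiction.

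(b) Take countable elementary submodels $M_0\in M_1\in\cdots$ of a large $H(\lambda)$ with $c\in M_0$. Put $a(i)=M_i\cap\omega_1$. Fix $k$, and let $m=|I_0\cup\dots\cup I_k|$. Define $T_m=\{b{\restriction}m:c(b)=c(a)\}$ and, for $i<m$,
$$T_i=\{t\in\omega_1^{\,i}:t^\frown\xi\in T_{i+1}\text{ for uncountably many }\xi\}.$$
All these sets belong to $M_0$.

By downward induction, $a{\restriction}i\in T_i$. Indeed, the set $\{\xi:(a{\restriction}i)^\frown\xi\in T_{i+1}\}$ belongs to $M_i$ and contains $a(i)\notin M_i$, so it is uncountable. In particular, $\emptyset\in T_0$.

Now choose $b(0),\dots,b(m-1)$ recursively, keeping $b{\restriction}i\in T_i$. At step $i$, elementarity of $M_{i+s(i)+1}$ lets us take $b(i)$ strictly between $a(i+s(i))$ and $a(i+s(i)+1)$. The resulting sequence lies in $T_m$, so it extends to the required $b$. ∎

### 4.2. The graph

A *node* $t$ consists of a countable ordinal $\operatorname{ht}(t)$, a graph on $\{\beta:\beta\le\operatorname{ht}(t)\}$, a label $a_\beta\in A$ for each vertex, and a *rank* in $\omega$ for each edge. We require the following.

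1. Each ordinal has at most one larger neighbour.
2. No two edges *cross*: there are no edges $\beta\gamma$ and $\beta'\gamma'$ with $\beta<\beta'<\gamma<\gamma'$.
3. The edges from any $\gamma$ to smaller ordinals have distinct ranks.
4. If $\beta<\gamma$ and $\beta\gamma$ is an edge of rank $k$, then $a_\gamma\lhd_ka_\beta$.

Write $t|\beta$ for the restriction of $t$ to the ordinals at most $\beta$. The nodes form a tree under restriction.

The vertices of $G$ are the nodes. Join $t$ to $t|\beta$ if $\beta$ is adjacent to $\operatorname{ht}(t)$ in $t$, and give this edge the same rank. Then $|G|=2^{\aleph_0}$, and colouring by height shows $\chi(G)\le\aleph_1$. By conditions 1 and 2, every finite chain of nodes induces a forest without crossing edges.

**Edge deletions.** Take $n$ nodes and put $k=\rho(n)$. By condition 3, at most $kn$ edges among them have rank less than $k$. Delete these edges. By condition 4, the top labels along any remaining odd cycle would form a closed walk forbidden by Lemma 4(a), since $n\le2s_k+1$. Hence $h_G(n)\le n\rho(n)$.

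**Independent sets.** Let $W$ be a set of $n$ nodes, with the tree order. Let $\ell$ be the number of its maximal elements. These form an independent set.

Link each element that has exactly one immediate successor in $W$ to that successor. This partitions $W$ into chains, which we call *segments*. The top of a segment is either maximal or has at least two immediate successors. Fewer than $\ell$ segments are of the second kind. An element outside a segment that is comparable with one of its members lies below the whole segment or above the whole segment.

Call $w\in W$ *up* if it has a neighbour in $W$ above its segment, and *down* if it has one below its segment.

A segment contains at most one element that is both up and down. For if $w<w'$ were two such elements, there would be a chain $u<w<w'<v$ with crossing edges $uw'$ and $wv$. A segment with a maximal top contains no up element. So fewer than $\ell$ elements of $W$ are both up and down.

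Consequently, either the non-up elements or the non-down elements number at least $(n-\ell)/2$. An edge between different segments joins an up element to a down element. So each of these two sets induces a disjoint union of forests. Thus
$$\alpha(G[W])\ge\max\{\ell,(n-\ell)/4\}\ge n/5.$$

**Uncountable chromatic number.** Suppose $c$ is a proper colouring of $G$ by $\omega$.

Write $t\sqsubset t'$ if $t'$ properly extends $t$ and no edge of $t'$ joins an ordinal at most $\operatorname{ht}(t)$ to one above $\operatorname{ht}(t)$. This order is $\sigma$-closed: add an isolated top vertex to the union of a countable chain.

For $a\in A$ and $n\in\omega$, say that:

- $t$ *rejects* $(a,n)$ if no $t'\sqsupset t$ has top label $a$ and colour $n$;
- $t$ *accepts* $(a,n)$ if no $t'\sqsupseteq t$ rejects it.

Both properties pass to $\sqsubset$-extensions. By $\sigma$-closure, the nodes that decide (accept or reject) any given countable set of pairs are dense. No node rejects $(a,n)$ for all $n$, since we may add an isolated top vertex labelled $a$.

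Force with this order, and let $K$ be the generic filter. No new countable sequences of ground-model elements appear, so $\omega_1$ and $A$ are unchanged. In the extension, put
$$S(a)=\{n:\text{some }t\in K\text{ accepts }(a,n)\}.$$
Each $S(a)$ is nonempty. We claim that some $a$ has the following property:
$$\text{for every }n\in S(a)\text{ there is }b_n\text{ with }a\lhd_nb_n\text{ and }n\in S(b_n).\tag{3}$$
Otherwise, choose for each $a$ a number $n(a)\in S(a)$ at which (3) fails. Lemma 4(b), applied in the extension, gives $a,b$ with $a\lhd_{n(a)}b$ and $n(a)=n(b)\in S(b)$. This contradicts the choice of $n(a)$.

Fix $a$ and $(b_n)$ as in (3), and put $S=S(a)$. These objects lie in the ground model. Take $t^*\in K$ deciding all the pairs $(a,n)$ and $(b_n,n)$. Then $t^*$ rejects $(a,n)$ for $n\notin S$ and accepts $(b_n,n)$ for $n\in S$.

Return to the ground model, and enumerate $S$ without repetition as $n_0,n_1,\dots$. By acceptance, choose $t^*\sqsubset t_0\sqsubset t_1\sqsubset\cdots$ such that $t_i$ has top label $b_{n_i}$ and colour $n_i$. Form $t$ from the union of the $t_i$ by adding a new top vertex labelled $a$, joined to each $\operatorname{ht}(t_i)$ by an edge of rank $n_i$.

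In the union, no edge goes upwards from $\operatorname{ht}(t_i)$ or passes over it. Hence $t$ is a node. Also $t\sqsupset t^*$, so rejection gives $c(t)=n_i$ for some $i$. But $t\sim t_i$ and $c(t_i)=n_i$, a contradiction. This proves Theorem B. ∎

## 5. Proof of Theorem C

Fix a graph $G$ on $\omega_1$ and $\varepsilon>0$ satisfying:

> $(\dagger)$ Every finite $H$ all of whose blow-ups are subgraphs of $G$ has $\alpha(H)\ge\varepsilon|H|$.

We construct a proper forcing that makes $G$ countably chromatic.

### 5.1. A random generic independent set of virtual vertices

Fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$. "Almost all" refers to $\mathcal U$. A *virtual vertex* is a function $g:\omega\to\omega_1$ with no fibre in $\mathcal U$. Let $\Gamma$ be the set of virtual vertices, so $|\Gamma|=2^{\aleph_0}$. Define
$$\Lambda(g)=\{y\in\omega_1:g(n)\sim y\text{ for almost all }n\}.$$
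Write $g\to h$ if $h(n)\in\Lambda(g)$ for almost all $n$.

**Lemma 5.** There is $\varphi:\Gamma\to\omega$ such that $g\to h$ implies $\varphi(g)\ne\varphi(h)$.

*Proof.* Given a list $g_1,\dots,g_k$, with repetitions allowed, let $H$ be the graph on $\{1,\dots,k\}$ in which $i<j$ are adjacent if $g_j\to g_i$.

Then $G$ contains a copy of $H$. To see this, choose vertices $v_j=g_j(n_j)$ for $j=1,\dots,k$ in turn, such that:

- $v_j$ differs from the earlier vertices;
- $v_j\in\Lambda(g_l)$ whenever $l>j$ and $g_l\to g_j$;
- $v_j\sim v_i$ whenever $i<j$ and $g_j\to g_i$.

Each requirement holds for almost all $n_j$. For the last one, this is because $v_i\in\Lambda(g_j)$.

Repeating each entry of the list $t$ times consecutively shows that $G$ contains $H[t]$. So $\alpha(H)\ge\varepsilon k$ by $(\dagger)$.

Pass to a largest independent set of $H$, reverse its order, and repeat the argument. We get at least $\varepsilon^2k$ positions of the list with no arrow in either direction between distinct positions. Applied to a long constant list, this also shows that $g\to g$ never holds.

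Apply Lemma 1 to the closed set of arrow-free subsets of $\Gamma$, with the functions $\tau\mapsto-\tau(g)$ and $C=-\varepsilon^2$. We obtain a measure $\mu$ on arrow-free sets with $p_g:=\mu\{\tau(g)=1\}\ge\varepsilon^2$ for all $g$.

The vectors $\xi_g=\tau(g)-p_g$ lie in the unit ball of $L^2(\mu)$. If $g\to h$, then $\langle\xi_g,\xi_h\rangle=-p_gp_h\le-\varepsilon^4$. Now apply Lemma 2(b). ∎

### 5.2. Side conditions

We use Todorčević's method of models as side conditions [T], in the form of the symmetric systems of Asperó and Mota [AM].

Let $\theta=(2^{\aleph_0})^+$ and $\mathfrak A=(H(\theta),\in,G,\mathcal U,\varphi)$, with the last three entries as constants. A *model* is a countable $N\prec\mathfrak A$. Its *level* is $\delta_N=N\cap\omega_1$.

If $N$ and $N'$ are isomorphic, let $\pi_{N,N'}$ be the unique isomorphism. It fixes every hereditarily countable element of $N$. In particular, $N\cap\Gamma=N'\cap\Gamma$. It also maps each model belonging to $N$ to an isomorphic model.

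A *symmetric system* is a finite set $\mathcal N$ of models such that, for $N,N'\in\mathcal N$:

- **(S1)** if $\delta_N=\delta_{N'}$, then $N\cong N'$ and $\pi_{N,N'}$ fixes $N\cap N'$ pointwise;
- **(S2)** if $\delta_N<\delta_{N'}$, then $N$ belongs to some member of $\mathcal N$ of level $\delta_{N'}$;
- **(S3)** if $\delta_N=\delta_{N'}$, then $\pi_{N,N'}$ maps $\mathcal N\cap N$ into $\mathcal N$.

The following amalgamation lemma is standard [AM]. We include its proof.

**Lemma 6.** Let $\mathcal N,\mathcal W$ be symmetric systems and $M\in\mathcal N$. Suppose $\mathcal N\cap M\subseteq\mathcal W\in M$. Then
$$\mathcal N'=\mathcal N\cup\{\pi_{M,M'}(W):W\in\mathcal W,\ M'\in\mathcal N,\ \delta_{M'}=\delta_M\}$$
is a symmetric system. All its members of level below $\delta_M$ have the form $\pi_{M,M'}(W)$.

*Proof.* The last assertion follows from (S2) and (S3) for $\mathcal N$. Then (S2) for $\mathcal N'$ follows from (S2) for $\mathcal N$ and $\mathcal W$.

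Below, $M_1,\dots,M_4$ denote members of $\mathcal N$ of level $\delta_M$. By (S1), $\pi_{M_1,M}$ and $\pi_{M_2,M}$ agree on $M_1\cap M_2$.

Suppose $N_i=\pi_{M,M_i}(W_i)$, for $i=1,2$, have the same level. Their isomorphism is the restriction of $\pi_{M,M_2}\circ\pi_{W_1,W_2}\circ\pi_{M_1,M}$. An element of $N_1\cap N_2$ pulls back to a single element of $W_1\cap W_2$, so it is fixed. This gives (S1). If $N=\pi_{M,M_3}(W)\in N_1$, then $\pi_{M_1,M}(N)=W\in W_1$. So $N$ is sent to $\pi_{M,M_2}(\pi_{W_1,W_2}(W))\in\mathcal N'$.

It remains to check (S3) when $K,K'\in\mathcal N$ have the same level, at least $\delta_M$, and $N=\pi_{M,M_3}(W)\in K$. Choose $K''\in\mathcal N$ of that level with $M_3=K''$ or $M_3\in K''$. Since $N\in K\cap K''$, we have
$$\pi_{K,K'}(N)=\pi_{K'',K'}(N)=\pi_{M,M_4}(W)\in\mathcal N',$$
where $M_4=\pi_{K'',K'}[M_3]$. ∎

### 5.3. The forcing

A *colour* is a pair $\sigma=(s,m)$, where $s\subseteq\omega$ is finite and $m\in\omega$. Write $s(\sigma)=s$. There are countably many colours.

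Let $b$ assign colours $\sigma_1,\dots,\sigma_r$ to distinct vertices $x_1,\dots,x_r\ge\delta_N$. Call $b$ *good over* the model $N$ if both of the following hold.

- **(G1)** If $g\in\Gamma\cap N$ and $\varphi(g)\in s(\sigma_j)$, then $x_j\notin\Lambda(g)$.
- **(G2)** There are $g_1,\dots,g_r\in\Gamma$, with values in $\delta_N$ and with $\varphi(g_j)\in s(\sigma_j)$, such that every $X\in N$ containing $\bar x=(x_1,\dots,x_r)$ contains $\bar g(n)=(g_1(n),\dots,g_r(n))$ for almost all $n$.

The empty assignment is good. Goodness is a first-order property of $(b,N)$ in $\mathfrak A$. Hence, for isomorphic models $M,M'$,
$$b,N\in M\text{ and }b\text{ is good over }N\ \Longrightarrow\ b\text{ is good over }\pi_{M,M'}(N).\tag{4}$$

A condition of $\mathbb P$ is a pair $p=(f_p,\mathcal N_p)$ such that:

1. $f_p$ is a proper colouring of a finite subset of $\omega_1$.
2. $\mathcal N_p$ is a symmetric system.
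3. For each $N\in\mathcal N_p$, the *block* $f_p{\restriction}[\delta_N,\delta')$ is good over $N$. Here $\delta'$ is the next level of $\mathcal N_p$, or $\omega_1$ if there is none.

Put $q\le p$ if $f_q\supseteq f_p$ and $\mathcal N_q\supseteq\mathcal N_p$.

**Lemma 7.** For each $x\in\omega_1$, the conditions that colour $x$ are dense.

*Proof.* Suppose $p$ does not colour $x$. If no level of $p$ is at most $x$, give $x$ any unused colour.

Otherwise, let $\delta$ be the largest such level, and let $N_1,\dots,N_d$ be the models of $p$ of that level. Let $\bar x$ list the $r\ge0$ vertices of the block at $\delta$.

Fix $l\le d$, and let $\bar g$ witness (G2) over $N_l$. Choose sets $\omega_1^{r+1}=X_0\supseteq X_1\supseteq\cdots$, each belonging to $N_l$ and containing $(\bar x,x)$, such that every set in $N_l$ containing $(\bar x,x)$ includes some $X_k$.

For each $n$, let $k(n)\le n$ be largest such that $(\bar g(n),z)\in X_{k(n)}$ for some $z$. By elementarity, we can choose such a $z=h_l(n)$ below $\delta$.

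The projection of $X_k$ to the first $r$ coordinates belongs to $N_l$ and contains $\bar x$. So $k(n)\ge k$ for almost all $n$. Consequently,
$$(\bar x,x)\in X\in N_l\ \Longrightarrow\ (\bar g(n),h_l(n))\in X\text{ for almost all }n.\tag{5}$$
For $z<\delta$, apply (5) to the set of tuples whose last entry is not $z$. This shows that $h_l\in\Gamma$.

Give $x$ an unused colour $\sigma$ with $s(\sigma)=\{\varphi(h_1),\dots,\varphi(h_d)\}$. The colouring remains proper, and (5) gives (G2) over every $N_l$.

For (G1), suppose that $g$ lies in one of these models, $\varphi(g)=\varphi(h_l)$, and $x\in\Lambda(g)$. The models are isomorphic, so $g\in N_l$, and hence $\Lambda(g)\in N_l$. By (5), $g\to h_l$. This contradicts Lemma 5. ∎

**Lemma 8.** Let $\lambda$ be large and regular, and let $M^*\prec H(\lambda)$ be countable with $\mathfrak A,\mathbb P\in M^*$. Put $M=M^*\cap H(\theta)$. Then every condition $q$ with $M\in\mathcal N_q$ is $(M^*,\mathbb P)$-generic. Consequently, $\mathbb P$ is proper.

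*Proof.* Properness follows from the first assertion, since $(f_p,\mathcal N_p\cup\{M\})$ is a condition for each $p\in\mathbb P\cap M^*$.

Let $D\in M^*$ be dense and open. Extending $q$, assume $q\in D$. We must find $q'\in D\cap M^*$ compatible with $q$.

Put $\delta=\delta_M$. List the nonempty blocks of $q$ at levels at least $\delta$ in increasing order. Let the $i$th block, for $1\le i\le k$, have vertices $\bar x_i=(x_{ij})_j$ and colours $(\sigma_{ij})_j$. By (S2), there is $N_i\in\mathcal N_q$ at its level with $M\subseteq N_i$.

Let $T_k$ be the set of tuples $(\bar z_1,\dots,\bar z_k)$ for which some $q'\in D$ satisfies
$$\mathcal N_{q'}\supseteq\mathcal N_q\cap M,\qquad f_{q'}=(f_q{\restriction}\delta)\cup\{(z_{ij},\sigma_{ij})\}_{i,j}.\tag{6}$$
The parameters of this definition lie in $M^*$, so $T_k\in M$. The condition $q$ shows that $(\bar x_1,\dots,\bar x_k)\in T_k$.

Call a set $X$ of tuples *$i$-large* if there are $g_j\in\Gamma$, with $\varphi(g_j)\in s(\sigma_{ij})$ for each $j$, such that $\bar g(n)\in X$ for almost all $n$. Define downwards
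$$T_{i-1}=\big\{t:\{\bar z:(t,\bar z)\in T_i\}\text{ is $i$-large}\big\}.$$
All $T_i$ belong to $M$.

By downward induction, $(\bar x_1,\dots,\bar x_i)\in T_i$. Indeed, the set
$$\{\bar z:(\bar x_1,\dots,\bar x_{i-1},\bar z)\in T_i\}$$
belongs to $N_i$ and contains $\bar x_i$. So it is $i$-large by (G2). In particular, the empty tuple lies in $T_0$.

We now choose $\bar z_1,\dots,\bar z_k\in M$. Suppose $(\bar z_1,\dots,\bar z_{i-1})\in T_{i-1}\cap M$. By elementarity, there are witnesses $g_j\in M$ that the corresponding section of $T_i$ is $i$-large.

Let $y\ge\delta$ be any vertex with $f_q(y)=\sigma_{ij}$. Its block is good over some $N_l\supseteq M$, so (G1) gives $y\notin\Lambda(g_j)$. Thus $g_j(n)\not\sim y$ for almost all $n$.

There are finitely many such pairs $(j,y)$. Choose one $n$ that works for all of them and also satisfies $(\bar z_1,\dots,\bar z_{i-1},\bar g(n))\in T_i$. Put $\bar z_i=\bar g(n)\in M$.

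At the end, elementarity gives $q'\in D\cap M^*$ satisfying (6). Put $f=f_q\cup f_{q'}$. This is a function with $f{\restriction}\delta=f_{q'}$. It is a proper colouring by the choice of the $\bar z_i$.

Let $\mathcal N'$ be the system given by Lemma 6 for $\mathcal N_q$ and $\mathcal W=\mathcal N_{q'}$. At levels at least $\delta$, the models and blocks of $(f,\mathcal N')$ are those of $q$. Below $\delta$, its levels and blocks are those of $q'$, and its models are the copies $\pi_{M,M'}(W)$ of models of $q'$. These blocks are good by (4). So $(f,\mathcal N')$ is a common extension of $q$ and $q'$. ∎

Under PFA, some filter meets the $\aleph_1$ dense sets of Lemma 7. The union of its colourings is a proper countable colouring of $G$. So no uncountably chromatic graph on $\omega_1$ satisfies $(\dagger)$, which is exactly $(*)$.

### 5.4. Consistency without large cardinals

Recall Shelah's *$\aleph_2$-properness isomorphism condition* (p.i.c.) for a poset $\mathbb P$. Let $\lambda$ be large and regular, and let $<$ well-order $H(\lambda)$. Suppose that:

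- $M_0^*,M_1^*\prec(H(\lambda),\in,<)$ are countable and contain $\mathbb P$;
- $i<j<\omega_2$, with $i\in M_0^*$, $j\in M_1^*$, $M_0^*\cap\omega_2\subseteq j$ and $M_0^*\cap i=M_1^*\cap j$;
- $\pi:M_0^*\to M_1^*$ is an isomorphism that fixes the intersection pointwise and sends $i$ to $j$.

The condition requires that for every $p\in\mathbb P\cap M_0^*$ there is an $(M_0^*,\mathbb P)$-generic $q\le p,\pi(p)$ forcing the following: each $r\in\mathbb P\cap M_0^*$ is in the generic filter if and only if $\pi(r)$ is.

We use the following theorem.

**Theorem** (Shelah [S, Chapter VIII, §2]). Assume CH. A countable support iteration of length $\omega_2$ of proper $\aleph_2$-p.i.c. posets is proper and has the $\aleph_2$-chain condition. Its initial segments of length less than $\omega_2$ preserve CH.

**Lemma 9.** $\mathbb P$ has the $\aleph_2$-p.i.c.

*Proof.* We may take $\mathfrak A$ to be the $<$-least structure of the above kind that gives rise to $\mathbb P$. Then both models contain $\mathfrak A$.

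Put $M_e=M_e^*\cap H(\theta)$. Then $\{M_0,M_1\}$ is a symmetric system. By Lemma 6 and (4),
$$q=\big(f_p,\ \mathcal N_p\cup\pi(\mathcal N_p)\cup\{M_0,M_1\}\big)$$
is a condition. It extends $p$ and $\pi(p)$, and it is generic by Lemma 8.

Let $q'\le q$ and $r\in\mathbb P\cap M_0^*$. We have $f_{\pi(r)}=f_r$. By (S3), $\mathcal N_r\subseteq\mathcal N_{q'}$ if and only if $\mathcal N_{\pi(r)}\subseteq\mathcal N_{q'}$. So $q'\le r$ if and only if $q'\le\pi(r)$. Hence $q$ forces the required equivalence. ∎

Start from GCH, and iterate the posets $\mathbb P$ with countable support for $\omega_2$ steps. At each intermediate stage CH and $2^{\aleph_1}=\aleph_2$ hold. So $\theta=\omega_2$, and the iterand has size at most $\aleph_2$. The iteration preserves $\omega_1$. By the chain condition, every graph on $\omega_1$ in the final model appears at an intermediate stage.

Property $(\dagger)$ depends only on the finite subgraphs of $G$, so it is absolute between these models. The usual bookkeeping therefore treats every graph on $\omega_1$ that satisfies $(\dagger)$ for some rational $\varepsilon>0$. All such graphs are countably chromatic in the final model, so $(*)$ holds there. This proves Theorem C. ∎
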